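# Hyperbolic programming cannot represent nonnegative polynomials, copositive matrices or separable states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cone of nonnegative forms of degree $2d$ in $n$ variables is a projected slice of a hyperbolicity cone only in Hilbert's cases, where it equals the cone of sums of squares. We obtain the corresponding sharp classifications for moment cones, copositive and completely positive matrices, positive maps and separable states. In particular, not every convex semialgebraic set is representable in hyperbolic programming. The results hold for hyperbolic polynomials of any degree in any number of variables, even if dual cones and closures are allowed. The main tool is a Kadison–Schwarz inequality valid for every hyperbolic polynomial.

## 1. Introduction

A real form $h$ on a finite-dimensional space $V$ is *hyperbolic* with respect to $e$ if $h(e)>0$ and $t\mapsto h(te-x)$ has only real roots for every $x\in V$. These roots are the *eigenvalues* of $x$. The points whose eigenvalues are all nonnegative form the *hyperbolicity cone* $\Lambda$.

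A *hyperbolic shadow* is an affine image of an affine slice of a hyperbolicity cone. These are the sets that hyperbolic programs can describe using auxiliary variables. Taking $h$ to be the determinant on symmetric matrices gives the *spectrahedral shadows* of semidefinite programming.

### Previous results

Let $P_{n,2d}$ be the cone of nonnegative forms of degree $2d$ in $n$ variables. Scheiderer [Sc] disproved the Helton–Nie conjecture by showing that $P_{n,2d}$ is a spectrahedral shadow only in Hilbert's cases. Fawzi [F] proved the analogous theorem for separable states, and Bodirsky, Kummer and Thom [BKT] proved it for copositive matrices.

These results would extend to hyperbolic shadows if every hyperbolicity cone were a spectrahedral shadow. That holds for smooth cones [NS], but it was recently disproved in general by OpenAI [O]. Hyperbolic programming is therefore strictly more expressive than semidefinite programming.

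Saunderson [Sa] proposed hyperbolic programming as a way to certify nonnegativity. Once its auxiliary data are fixed, each of his certificate schemes produces a linear image of a hyperbolicity cone inside $P_{n,2d}$. Ng and Saunderson [NgS] showed that two particular formats, hyperwrons and degree-restricted hyperzouts, miss some nonnegative forms. In contrast, Cao and Wang [CW] showed that every nonnegative form is a hyperzout if the hyperbolic polynomial may depend on the form. As they point out, this does not give a fixed cone over which to optimize.

The remaining question is whether one hyperbolic program, of any format and size, can describe $P_{n,2d}$. To my knowledge, no convex semialgebraic set was previously known not to be a hyperbolic shadow.

### New results

We work with a class that contains all hyperbolic shadows. A *primal–dual hyperbolic shadow* is an affine image of an affine slice of $\Lambda_1\times\Lambda_2^*$, where $\Lambda_1,\Lambda_2$ are hyperbolicity cones and $*$ denotes the dual cone.

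Let $\mathrm{COP}_n$ be the cone of quadratic forms nonnegative on $\mathbb R^n_{\ge0}$. Let $\mathrm{Pos}_{m,n}$ be the cone of nonnegative bihermitian forms $(\xi\otimes\eta)^*W(\xi\otimes\eta)$ on $\mathbb C^m\times\mathbb C^n$. It is isomorphic to the cone of positive maps $M_m(\mathbb C)\to M_n(\mathbb C)$.

**Theorem 1.** *Let $C$ be one of the following cones, or its dual.*

| | Cone | Dual cone | Classical cases |
|---|---|---|---|
| (a) | $P_{n,2d}$ | moment cone | $n\le2$, or $2d=2$, or $(n,2d)=(3,4)$ |
| (b) | $\mathrm{Pos}_{m,n}$, with $m,n\ge2$ | separable states | $mn\le6$ |
| (c) | $\mathrm{COP}_n$ | completely positive matrices | $n\le4$ |

*Then $C$ is a hyperbolic shadow exactly in the classical cases. In all other cases, $C$ is not even the closure of a primal–dual hyperbolic shadow.*

In the classical cases these cones are spectrahedral shadows, by the theorems of Hilbert [H], Størmer and Woronowicz [St, W], and Diananda [D]. The negative statement is new. It implies the three semidefinite classifications above, and its proof does not use them.

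With one more variable, even infinite hierarchies fail.

**Theorem 2.** *Suppose $n\ge4$ and $2d\ge6$, or $n\ge5$ and $2d\ge4$. Then $P_{n,2d}$ is not a countable union of primal–dual hyperbolic shadows.*

So outside Hilbert's cases, no finite list of hyperbolic certificate schemes is complete, even if certificates may be added together. In the range of Theorem 2, no countable list is complete.

### Method

We follow Scheiderer's strategy of rescaling a hypothetical lift near a point where it is analytic. His argument then factors a positive semidefinite matrix to obtain a sum of squares. General hyperbolicity cones have no such factorization. We replace it with the following inequality.

**Theorem 3.** *Let $h$ be hyperbolic with respect to $e$, with cone $\Lambda$. Let $b_1,\dots,b_N\in\Lambda$ have sum $e$, let $c_1,\dots,c_N\in\mathbb R$, and put $a=\sum_j c_jb_j$. For $\alpha<\beta$, the number of negative eigenvalues of*
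$$\sum_j(c_j-\alpha)(c_j-\beta)\,b_j$$
*is at most the number of eigenvalues of $a$ in $(\alpha,\beta)$. Eigenvalues are counted with multiplicity.*

For matrices this follows from Kadison's inequality $\sum c_j^2b_j\succeq a^2$ [K]. Theorem 3 holds even though $a^2$ has no meaning in general. It forces the rescaled limits of a lift to dominate squares of polynomials, with equality at a prescribed point. Classical extremal forms violate this condition.

## 2. Background

Write $x\preceq y$ if $y-x\in\Lambda$, and let $\nu_h(x)$ be the number of negative eigenvalues of $x$. We use basic semialgebraic geometry [BCR] and three published results.

**Gårding [G].** The cone $\Lambda$ is closed and convex, with $e$ in its interior. The form $h$ is hyperbolic with respect to every interior point, with the same cone. In particular, $h(x+iy)\ne0$ for $x\in V$ and $y\in\operatorname{int}\Lambda$. Also, $h$ is invariant under translation by the lineality space $\Lambda\cap-\Lambda$.

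**Helton–Vinnikov [HV, LPR].** For $x,y\in V$ there are real symmetric matrices $X,Y$ of size $\deg h$ such that
$$h(te-rx-sy)=h(e)\det(tI-rX-sY).$$
The corresponding inequality for symmetric matrices therefore gives
$$\nu_h(x+y)\le\nu_h(x)+\nu_h(y).\tag{1}$$

**Lourenço–Roshchina–Saunderson [LRS].** Every face of a hyperbolicity cone is a hyperbolicity cone in its linear span.

We also need the following standard fact.

**Lemma 4.** *For $x\in\Lambda$, the cone $\overline{\Lambda+\mathbb Rx}$ is a hyperbolicity cone.*

*Proof.* Let $x$ have $r$ nonzero eigenvalues. Given $y$, choose $X,Y$ as above. Then $h(y+sx)$ has degree at most $r$ in $s$. Let $h_x(y)$ be the coefficient of $s^r$, which is a form in $y$.

The polynomial $h_x(te-y)$ is a positive multiple of the characteristic polynomial of the compression of $Y$ to $\ker X$. So $h_x$ is hyperbolic with respect to $e$. This compression is positive definite exactly when $Y+sX$ is positive definite for some $s$. Hence the open hyperbolicity cone of $h_x$ is $\operatorname{int}\Lambda+\mathbb Rx$. ∎

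## 3. The Kadison–Schwarz inequality

Let $\mathbb H$ be the open upper half-plane and $\mathbf 1=(1,\dots,1)$. Products and reciprocals of vectors are taken entrywise. Call a real form $p$ in $N$ variables *stable* if $p(\mathbf 1)>0$ and $p$ has no zero in $\mathbb H^N$. A stable form is hyperbolic with respect to $\mathbf 1$.

If $p$ is stable of degree $D$, then
$$p^\vee(z)=(z_1\cdots z_N)^D\,p(1/z)$$
is stable of degree $D(N-1)$, because $z\mapsto-1/z$ preserves $\mathbb H$. We need to know how this familiar operation affects signatures.

**Lemma 5.** *Let $x\in\mathbb R^N$ have nonzero entries, of which $\sigma(x)$ are negative. If $p(x)\neq0$, then*
$$\nu_{p^\vee}(1/x)=D\,\sigma(x)-\nu_p(x).$$

*Proof.* For a stable form $q$, let $\theta_q$ be the continuous argument of $q$ on $\mathbb H^N$ with $\theta_q(i\mathbf 1)=\frac\pi2\deg q$. It is invariant under positive scaling.

Let $y\in\mathbb R^N$ have $q$-eigenvalues $\lambda_j$. Then $q(y+is\mathbf 1)=q(\mathbf 1)\prod_j(\lambda_j+is)$. For $s>0$ it follows that
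$$\theta_q(y+is\mathbf 1)=\sum_j\operatorname{Arg}(\lambda_j+is),$$
since both sides are continuous arguments with the same limit as $s\to\infty$. If $q(y)\ne0$, then $\theta_q$ extends continuously to $y$. Letting $s\downarrow0$ shows that its value there is $\pi\nu_q(y)$.

The map $z\mapsto1/\bar z$ preserves $\mathbb H^N$, and $p(1/z)=\overline{p(1/\bar z)}$. Therefore
$$\theta_{p^\vee}(z)=D\sum_j\operatorname{Arg}z_j-\theta_p(1/\bar z),$$
because both sides are continuous arguments of $p^\vee$ that agree at $i\mathbf 1$. Now let $z\to1/x$. ∎

*Proof of Theorem 3.* Put $p(z)=h(\sum_j z_jb_j)$. For $z\in\mathbb H^N$ we have
$$\sum_j(\operatorname{Im}z_j)\,b_j\succeq(\min_j\operatorname{Im}z_j)\,e,$$
so $p$ is stable. Since $\sum b_j=e$, we also have $\nu_p(z)=\nu_h(\sum z_jb_j)$ for real $z$.

Let $x=c-\alpha\mathbf 1$ and $y=c-\beta\mathbf 1$. As a polynomial in $(\alpha,\beta)$, the value $p(xy)$ is not identically zero, since it is positive when $\alpha,\beta<\min c_j$. A sufficiently small perturbation cannot decrease $\nu_p(xy)$. After shrinking the interval slightly, we may therefore assume that $p(x)$, $p(y)$, $p(xy)$ and all entries of $x$ and $y$ are nonzero.

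We have
$$\frac1y=\frac1x+\frac{\beta-\alpha}{xy},\qquad \sigma(y)=\sigma(x)+\sigma(xy).$$
Apply (1) for the form $p^\vee$ to the first identity, and use Lemma 5. By the second identity the terms involving $\sigma$ cancel, leaving
$$\nu_p(xy)\le\nu_p(y)-\nu_p(x)=\nu_h(a-\beta e)-\nu_h(a-\alpha e).$$
The right side is the number of eigenvalues of $a$ in $(\alpha,\beta)$. ∎

**Corollary 6.** *Let $\mu>0$, and let $a\in\Lambda$ have no eigenvalue in $(0,\mu)$. Suppose $a=\sum_j c_jb_j$ with $c_j\in\mathbb R$ and $0\preceq b_j\preceq e$. Then every $\ell\in\Lambda^*$ satisfies*
$$\sqrt{\mu\,\ell(a)}\le\sum_j|c_j|\sqrt{\ell(b_j)}.$$

*Proof.* Take $s_j>0$ with $\sum s_j=1$. Apply Theorem 3 to the elements $s_jb_j$ with coefficients $c_j/s_j$, together with $e-\sum s_jb_j$ with coefficient $0$. For the interval $(0,\mu)$ it gives
$$\sum_j\frac{c_j^2}{s_j}\,b_j-\mu a\in\Lambda.$$
Apply $\ell$ and take the infimum over the $s_j$. ∎

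## 4. Rescaled limits dominate squares

Let $X=\mathbb R^r\times\mathbb R^k_{\ge0}$. Give the coordinates positive integer weights $w_i$, and put $\delta_\tau t=(\tau^{w_i}t_i)_i$. Let $M$ be a positive integer.

**Proposition 7.** *Let $\Lambda\subset V$ be a hyperbolicity cone. Let $\phi$ be a $V$-valued map, analytic near $0$, with $\phi(t)\in\Lambda$ for $t\in X$ near $0$. Let $\ell_\tau\in\Lambda^*$ be bounded as $\tau\downarrow0$. Suppose the finite limit*
$$F(t)=\lim_{\tau\downarrow0}\tau^{-M}\ell_\tau(\phi(\delta_\tau t))$$
*exists for every $t\in X$. Then there is a real polynomial $g$ with*
$$g^2\le F\ \text{ on }X,\qquad g(0)^2=F(0).$$

*Proof.* Let $\mathcal P$ be the space of polynomials of ordinary degree at most $M$. Suppose that finitely many $t_j\in X$ and $c_j\in\mathbb R$ satisfy $q(0)=\sum c_jq(t_j)$ for all $q\in\mathcal P$. We claim that
$$\sqrt{F(0)}\le\sum_j|c_j|\sqrt{F(t_j)}.\tag{2}$$

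Put $a=\phi(0)$ and $b_j=\phi(\delta_\tau t_j)$. The space $\mathcal P$ is invariant under $\delta_\tau$, so Taylor's theorem gives
$$R:=a-\sum_j c_jb_j=O(\tau^{M+1}).$$

Fix $e_0\in\operatorname{int}\Lambda$ and $\eta>0$, and use $e=a+\eta e_0$ as the hyperbolicity direction. If $a$ has eigenvalues $\lambda_i$ with respect to $e_0$, then
$$h(se-a)=h(e_0)\prod_i\bigl(s\eta-(1-s)\lambda_i\bigr).$$
Its eigenvalues with respect to $e$ are thus $\lambda_i/(\lambda_i+\eta)$. They avoid an interval $(0,\mu_\eta)$, where $\mu_\eta\to1$ as $\eta\downarrow0$.

Since $b_j\to a$ and $e-a\in\operatorname{int}\Lambda$, we have $0\preceq b_j\preceq e$ for small $\tau$. Choose $\rho>0$ with $\rho=O(\tau^{M+1})$ and $-\rho e\preceq R\preceq\rho e$. Then $R=\rho b_+-\rho b_-$, where $b_\pm=\frac12(e\pm R/\rho)$ lie between $0$ and $e$. Corollary 6 yields
$$\sqrt{\mu_\eta\,\ell_\tau(a)}\le\sum_j|c_j|\sqrt{\ell_\tau(b_j)}+2\rho\sqrt{\ell_\tau(e)}.$$
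Divide by $\tau^{M/2}$, let $\tau\downarrow0$, and then let $\eta\downarrow0$. This proves (2).

The evaluations $\mathrm{ev}_t$ with $t\in X$ span $\mathcal P^*$. Define a seminorm on $\mathcal P^*$ by
$$\|u\|=\inf\Bigl\{\sum_j|c_j|\sqrt{F(t_j)}\ :\ u=\sum_j c_j\,\mathrm{ev}_{t_j},\ t_j\in X\Bigr\}.$$
Then $\|\mathrm{ev}_t\|\le\sqrt{F(t)}$, with equality at $t=0$ by (2). By Hahn–Banach there is $g\in\mathcal P^{**}=\mathcal P$ with $|u(g)|\le\|u\|$ for all $u$ and $g(0)=\|\mathrm{ev}_0\|$. ∎

The limits we need come from the next observation.

**Lemma 8.** *Let $S_1,S_2$ be analytic near $0$ and nonnegative on $X$ near $0$. Suppose their sum is a weighted homogeneous polynomial $S$ of degree $M$. Then $\tau^{-M}S_i(\delta_\tau t)$ converges to a weighted homogeneous polynomial $F_i$ of degree $M$. Moreover $F_i\ge0$ on $X$ and $F_1+F_2=S$.*

*Proof.* For $t\in X$ and small $\tau$ we have $0\le\tau^{-M}S_i(\delta_\tau t)\le S(t)$. So the Taylor components of $S_i$ of weighted degree below $M$ vanish on $X$, and hence identically. The limit is the component of degree $M$. ∎

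## 5. From lifts to analytic factorizations

Call a closed convex cone $C$ *factorizable* if there are hyperbolicity cones $\Lambda_1,\Lambda_2$ and semialgebraic maps
$$A=(A_1,A_2):C\to\Lambda_1\times\Lambda_2^*,\qquad B=(B_1,B_2):C^*\to\Lambda_1^*\times\Lambda_2,$$
both bounded on bounded sets, such that
$$\langle\ell,v\rangle=\langle B_1(\ell),A_1(v)\rangle+\langle B_2(\ell),A_2(v)\rangle\qquad(v\in C,\ \ell\in C^*).$$
The definition is symmetric: **$C$ is factorizable if and only if $C^*$ is.**

The next lemma adapts the factorization theorem of Gouveia, Parrilo and Thomas [GPT]. Facial reduction supplies boundedness and handles closures.

**Lemma 9.** *Let $Y$ be a nonempty primal–dual hyperbolic shadow whose closed conic hull $C$ is pointed. Then $C$ is factorizable.*

*Proof.* Let $\mathcal K$ be the class of cones isomorphic to $\Lambda_1\times\Lambda_2^*$ with both $\Lambda_i$ pointed. Each cone is regarded in its linear span. This class is closed under duality.

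It is also closed under taking exposed faces. Faces of $\Lambda_1$ are hyperbolicity cones by [LRS]. An exposed face $\Lambda_2^*\cap x^\perp$, with $x\in\Lambda_2$, is dual to $\overline{\Lambda_2+\mathbb Rx}$ modulo its lineality space, and this quotient is a hyperbolicity cone by Lemma 4.

Consequently, for $x\in K\in\mathcal K$, the cone $\overline{K+\mathbb Rx}$ modulo its lineality space belongs to $\mathcal K$, being dual to $K^*\cap x^\perp$.

In a representation of $Y$, write free variables as differences of nonnegative variables, and homogenize with one further nonnegative variable. This gives
$$C=\overline{\pi(K\cap L)}$$
with $K\in\mathcal K$, a linear subspace $L$, and a linear map $\pi$ on $L$. Choose such a representation with $\dim K$ minimal.

*The subspace $L$ meets $\operatorname{int}K$.* Otherwise $K\cap L$ lies in a proper exposed face, which could replace $K$.

*No nonzero $x\in K\cap L$ has $\pi(x)=0$.* Suppose there is one, and put $T=\overline{K+\mathbb Rx}$. Since $L$ meets $\operatorname{int}K$, the cone $T\cap L$ is the closure of $(K\cap L)+\mathbb Rx$. Hence $\overline{\pi(T\cap L)}=C$. Let $W$ be the lineality space of $T$, which contains $x$. Since $C$ is pointed, $\pi$ vanishes on $W\cap L$. Passing to the quotient by $W$ gives a smaller representation, a contradiction.

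The second property gives $\|x\|\le c\|\pi(x)\|$ on $K\cap L$ for some constant $c$. So $\pi(K\cap L)$ is closed and equals $C$. Let $A(v)$ be the preimage of $v$ of least Euclidean norm in $K\cap L$.

Fix $e\in L\cap\operatorname{int}K$. For $\ell\in C^*$, the functional $\ell\circ\pi$ extends to an element of $K^*$ by Hahn–Banach. Let $B(\ell)$ be the extension of least norm. Then
$$\|B(\ell)\|\le c'\langle B(\ell),e\rangle=c'\,\ell(\pi(e))$$
for some constant $c'$. Both $A$ and $B$ are semialgebraic by the Tarski–Seidenberg theorem. ∎

We also need a version of the Abhyankar–Jung theorem. A *monomial map* will mean a map $m(t)=(\prod_jt_j^{m_{ij}})_{i=1}^k$ whose exponent matrix is nonsingular and has positive integer entries. Such a map is a group automorphism of $\mathbb R^k_{>0}$ and satisfies $m(0)=0$.

**Lemma 10.** *Let $U\subset\mathbb R^r$ be an open ball, where $r=0$ is allowed. Let $\psi$ be a bounded semialgebraic map on $U\times(0,1)^k$. There are $y_0\in U$ and a monomial map $m$ such that $\psi(y,m(t))$ agrees, near $(y_0,0)$ and for $t>0$, with a map analytic at $(y_0,0)$.*

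*Proof.* Each coordinate of $\psi(y,x)$ is a root of a squarefree real polynomial $P(y,x,T)$ of positive degree in $T$. Also, $\psi$ is continuous outside a proper algebraic set. Choose a nonzero polynomial
$$\Delta=\sum_\alpha\Delta_\alpha(y)x^\alpha$$
that vanishes on this set and is divisible by the leading coefficients and discriminants of all the $P$.

A generic positive weight vector is minimized at a unique exponent $\alpha_0$ of $\Delta$, and nearby weights have the same unique minimizer. So there are $k$ linearly independent positive integer vectors with this property. Use them as the columns of the exponent matrix of $m$, and choose $y_0\in U$ with $\Delta_{\alpha_0}(y_0)\ne0$. Then $\Delta(y,m(t))$ is a monomial in $t$ times a polynomial that is nonzero at $(y_0,0)$. The same is true of each of its factors.

Take a small complex polydisc about $(y_0,0)$ and remove the set $t_1\cdots t_k=0$. Over this domain the roots of each $P(y,m(t),T)$ form a finite unramified covering. The fundamental group of the domain is $\mathbb Z^k$. After replacing every $t_j$ by a suitable common power, the roots therefore become single-valued holomorphic functions.

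By continuity, each coordinate of $\psi(y,m(t))$ equals one of these roots on the connected set of real points with $t>0$. A monomial multiple of this root is bounded, because the leading coefficient of $P$ is a monomial times a unit. By Riemann's extension theorem, the root has the form $t^{-\beta}R(y,t)$ with $R$ holomorphic on the polydisc.

If $\beta_j>0$, boundedness of $\psi$ forces $R$ to vanish on a real open subset of $\{t_j=0\}$. Hence $t_j$ divides $R$. Cancelling repeatedly removes the denominator. ∎

## 6. An obstruction from translations and dilations

For a polynomial $g$, let $g^{[j]}$ denote its homogeneous part of degree $j$.

**Theorem 11.** *Let $f$ be a nonnegative polynomial of degree $2d$ on $\mathbb R^r$, with homogenization $\tilde f(z,\varepsilon)=\varepsilon^{2d}f(z/\varepsilon)$. Let $C$ be factorizable and let $U\subset\mathbb R^r$ be an open ball. Suppose there are bounded semialgebraic maps $v:U\times(0,1)\to C$ and $\ell:U\to C^*$ with*
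$$\langle\ell(y),v(x,\varepsilon)\rangle=\tilde f(y-x,\varepsilon).\tag{3}$$
*Then for every $p\in\mathbb R^r$ there is a real polynomial $g$ with*
$$g^2\le f\ \text{ on }\mathbb R^r,\qquad g^{[d]}(p)^2=f^{[2d]}(p).$$
*In particular, $f$ dominates the square of a nonzero polynomial.*

*Proof.* Apply Lemma 10 to the map $(x,\varepsilon)\mapsto(A(v(x,\varepsilon)),B(\ell(x)))$, and translate the resulting base point to $0$. For some $N\ge1$, the maps
$$\phi_i(x,t)=A_i(v(x,t^N)),\qquad\chi_i(y)=B_i(\ell(y))$$
extend analytically near the origin. Since the cones are closed, these maps take values in their respective cones for $t\ge0$.

The two functions $\langle\chi_i(y),\phi_i(x,t)\rangle$ are nonnegative for $t\ge0$ and have sum $\tilde f(y-x,t^N)$. Apply Lemma 8 with weight $N$ for $x$ and $y$, weight $1$ for $t$, and $M=2dN$.

Each limit polynomial lies between $0$ and $\tilde f(y-x,t^N)$ when $t\ge0$. For fixed $y-x$ and $t\geq 0$ it is therefore bounded in $x$, and so independent of $x$. Write the limits as $F_i(y-x,t)$, and put $f_i(z)=F_i(z,1)$. Then
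$$f_1+f_2=f,\qquad f_i\ge0,\qquad f_i^{[2d]}(z)=F_i(z,0).$$
For each $i$ we now find $g_i$ with $g_i^2\le f_i$ and $g_i^{[d]}(p)^2=f_i^{[2d]}(p)$.

*Case $i=1$.* Apply Proposition 7 to the map $\phi_1$ and the functionals $\chi_1(\tau^Np)$. The limit is $F_1(p-x,t)$. Substituting $z=p-x$, we obtain a polynomial $G(z,t)$ with $G^2\le F_1$ for $t\ge0$ and $G(p,0)^2=F_1(p,0)$.

We have $|G(\tau^Nz,\tau t)|\le\tau^{dN}\sqrt{F_1(z,t)}$ for all $\tau>0$ and $t\ge0$. Letting $\tau\to0$ and $\tau\to\infty$ shows that $G$ is weighted homogeneous of degree $dN$. Thus $g_1=G(\cdot,1)$ satisfies $g_1^{[d]}=G(\cdot,0)$ and has the required properties.

*Case $i=2$.* For $R>0$, apply Proposition 7 to the map $\chi_2$ and the functionals $\phi_2(-\tau^NRp,\tau)$. The limit is $f_2(y+Rp)$. After translating, we obtain a polynomial $q_R$ with $q_R^2\le f_2$ and $q_R(Rp)^2=f_2(Rp)$.

The polynomials $q$ with $q^2\le f_2$ have degree at most $d$ and form a compact set. Let $g_2$ be a subsequential limit of $q_R$ as $R\to\infty$. Dividing the last equality by $R^{2d}$ gives $g_2^{[d]}(p)^2=f_2^{[2d]}(p)$.

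Finally, let $(\alpha_1,\alpha_2)$ be a unit vector parallel to $(g_1^{[d]}(p),g_2^{[d]}(p))$. By Cauchy–Schwarz, $g=\alpha_1g_1+\alpha_2g_2$ has the required properties. ∎

## 7. Nonnegative polynomials

Consider the Motzkin and Choi–Lam polynomials (see [CL]):
$$f_M=1+x^4y^2+x^2y^4-3x^2y^2,\qquad f_Q=1+x^2y^2+y^2z^2+z^2x^2-4xyz.$$
Both are nonnegative by the AM–GM inequality.

Neither dominates a nonzero square. Indeed, $g^2\le f$ forces the Newton polytope of $g$ to lie in half that of $f$ [R], and forces $g$ to vanish at the zeros of $f$.

- For $f_M$, this gives $g\in\operatorname{span}(1,xy,x^2y,xy^2)$, vanishing on $\{\pm1\}^2$.
- For $f_Q$, it gives $g\in\operatorname{span}(1,xy,yz,zx)$, vanishing at the four sign vectors with $xyz=1$.

In each case the four monomials restrict to the four distinct characters of a group of order four. Hence $g=0$.

The next theorem contains Theorem 1(a) as the case $S=\mathbb R^{n-1}$.

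**Theorem 12.** *Let $S$ be a semialgebraic set. Suppose $\dim S\ge2$ and $2d\ge6$, or $\dim S\ge3$ and $2d\ge4$. Let $C$ be the cone of nonnegative functions on $S$ given by polynomials of degree at most $2d$. Then neither $C$ nor $C^*$ is the closure of a primal–dual hyperbolic shadow.*

*Proof.* The cone $C$ is pointed. It spans the space of polynomial functions of degree at most $2d$ on $S$, since squares do, so $C^*$ is pointed too. By Lemma 9 and symmetry, it suffices to show that $C$ is not factorizable.

Take $(f,r)=(f_M,2)$ in the first case and $(f,r)=(f_Q,3)$ in the second. Since $\dim S\ge r$, some coordinate projection $\mathrm{pr}:S\to\mathbb R^r$ has a bounded semialgebraic section $s$ over an open ball $U$. Let
$$v(x,\varepsilon)=\tilde f(\mathrm{pr}(\cdot)-x,\varepsilon),$$
and let $\ell(y)$ be evaluation at $s(y)$. Then (3) holds. If $C$ were factorizable, Theorem 11 would give a nonzero square below $f$, which is impossible. ∎

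*Proof of Theorem 2.* Identify $P_{n,2d}$ with the nonnegative polynomials of degree at most $2d$ on $\mathbb R^{n-1}$. The hypotheses allow us to regard the homogenization of $f_M$ or of $f_Q$ as a form $f$ on $\mathbb R^{n-1}$ of degree at most $2d$. Fixing the homogenizing variable at any nonzero value, and any unused variables at any values, shows that $f$ dominates no nonzero square. Since $f$ is homogeneous, $\tilde f(z,\varepsilon)=f(z)$.

Let $Y\subset P_{n,2d}$ be a nonempty primal–dual hyperbolic shadow. Its closed conic hull $C$ is factorizable by Lemma 9, and point evaluations lie in $C^*$. By Theorem 11, the semialgebraic set
$$\{x\in\mathbb R^{n-1}:f(\cdot-x)\in C\}$$
contains no ball. It therefore has measure zero. Given countably many such sets $Y$, almost every translate of $f$ lies outside all of them. ∎

## 8. Positive maps and separable states

We prove Theorem 1(b). Both $\mathrm{Pos}_{m,n}$ and its dual are pointed, so it suffices to show that $\mathrm{Pos}_{m,n}$ is not factorizable.

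Let $W(\xi,\eta)$ be a nonnegative bihermitian form such that $f(z,z')=W((1,z),(1,z'))$ has degree four. Then
$$\tilde f\bigl((z,z')-(x,x'),\varepsilon\bigr)=W\bigl((\varepsilon,z-x),(\varepsilon,z'-x')\bigr).$$
The right side is the value at $((1,z),(1,z'))$ of a nonnegative bihermitian form, obtained from $W$ by linear substitutions in $\xi$ and $\eta$. So (3) holds for $C=\mathrm{Pos}_{m,n}$. Here $z,z'$ may range over complex vectors, viewed as real variables, or only over real vectors.

A form in smaller dimensions can be used in larger ones by ignoring coordinates. It therefore suffices to violate the conclusion of Theorem 11 in dimensions $(3,3)$ and $(2,4)$.

### Dimensions $(3,3)$

The real biquadratic form
$$F(x,y)=\sum_ix_i^2y_i^2+\sum_ix_i^2y_{i+1}^2-2\sum_{i<j}x_ix_jy_iy_j,$$
with indices modulo $3$, is nonnegative [CL]. Write $F=\Phi(xx^T,yy^T)$ with $\Phi$ bilinear on real symmetric matrices. Then $\Phi(\operatorname{Re}\xi\xi^*,\operatorname{Re}\eta\eta^*)$ is a nonnegative bihermitian form extending $F$. We use real $z,z'$.

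A polynomial $g$ with $g^2\le f$ is affine in each of $z$ and $z'$. It homogenizes to a bilinear form $G=\sum G_{ij}x_iy_j$ with $G^2\le F$. The zeros $(e_{i+1},e_i)$ of $F$ give $G_{i+1,i}=0$. The zeros $x=y\in\{\pm1\}^3$ give $G_{ij}+G_{ji}=0$ for $i\ne j$. So $G$ is diagonal.

At $x=se_i+e_{i+1}$ and $y=e_i+se_{i+1}$ we have
$$F=s^4,\qquad G=s\,(G_{ii}+G_{i+1,i+1}).$$
Letting $s\to0$ gives $G_{ii}+G_{i+1,i+1}=0$ for all three $i$. Hence $G=0$, and the conclusion of Theorem 11 fails.

### Dimensions $(2,4)$

We use a positive map from the Woronowicz family [HK], which Fawzi also used [F]. For $\alpha\in\mathbb C$, put $\beta=\bar\alpha$ and $\Delta=3\alpha\beta-2\alpha-2\beta+4$. Let
$$T(\alpha)=\begin{pmatrix}\Delta&2\alpha-2&0&0\\2\beta-2&2&\alpha&0\\0&\beta&2\alpha\beta&-\alpha(\beta+2)\\0&0&-\beta(\alpha+2)&2\alpha\beta+4\end{pmatrix}.$$
Its leading principal minors are
$$2|\alpha|^2+|\alpha-2|^2,\qquad 2|\alpha|^2+4,\qquad |\alpha|^2|\alpha+2|^2,\qquad 0.$$
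So $T(\alpha)$ is positive semidefinite for $\alpha\neq0,-2$, and by continuity for all $\alpha$. Its kernel contains
$$k=\bigl(2\alpha(\alpha-1),\ -\alpha\Delta,\ 2\alpha\beta+4,\ \beta(\alpha+2)\bigr)^T.$$

Let $f=\eta^*T(\alpha)\eta$ with $\eta=(1,\eta_2,\eta_3,\eta_4)^T$. This is a dehomogenized nonnegative bihermitian form. If $g^2\le f$, growth in each group of variables forces
$$g=g_0+\operatorname{Re}(v_2\eta_2+v_3\eta_3+v_4\eta_4),\qquad v_j=a_j+b_j\alpha+c_j\beta,$$
where $a_j,b_j,c_j\in\mathbb C$ and $g_0$ is real-valued and affine in $\alpha,\beta$.

Put $L=v_2k_2+v_3k_3+v_4k_4$. Since $g$ vanishes at $\eta=k/k_1$,
$$2g_0k_1\bar k_1+L\bar k_1+\bar Lk_1=0.$$
This is an identity in $\mathbb C[\alpha,\beta]$, where $k_1$ and $\bar k_1=2\beta(\beta-1)$ are coprime. So $L=k_1Q$ for a polynomial $Q$ with $Q+\bar Q=-2g_0$. We draw three consequences.

1. The quadratic part of $Q$ is $-\frac32(b_2\alpha\beta+c_2\beta^2)$. Since $Q+\bar Q$ is affine, $c_2=0$.
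2. Setting $\alpha=0$ in $L$ gives $4(a_3+c_3\beta)+2\beta(a_4+c_4\beta)=0$. So $c_4=0$ and $a_4=-2c_3$.
3. Setting $\alpha=1$ gives $(\beta+2)(2v_3-v_2)|_{\alpha=1}+3\beta(a_4+b_4)=0$. The coefficient of $\beta^2$ gives $2c_3=c_2$, and $\beta=-2$ gives $a_4+b_4=0$.

Together these force $v_4=0$. At $p=(\alpha,\eta_2,\eta_3,\eta_4)=(1,0,0,1)$ we therefore have $g^{[2]}(p)=0$, whereas $f^{[4]}(p)=2$. The conclusion of Theorem 11 fails again. This proves Theorem 1(b). ∎

## 9. Copositive matrices

For Theorem 1(c) we replace translations by diagonal scalings. The use of the Horn form together with fractional exponents follows [BKT]. The Horn form
$$H(w)=\Bigl(\sum_{j\in\mathbb Z/5}w_j\Bigr)^2-4\sum_{j\in\mathbb Z/5}w_jw_{j+1}$$
is copositive [HN]. On the face $\Gamma_j$ of the orthant spanned by $e_{j-1},e_j,e_{j+1}$, it equals $(w_{j-1}-w_j+w_{j+1})^2$.

A *Puiseux form* of degree $r$ is a function on $\mathbb R^5_{>0}$ that is a finite real combination of monomials $w^\alpha$ with $\alpha\in\mathbb Q^5$ and $\sum\alpha_j=r$. If it is bounded on $(0,1)^5$, then all its exponents are nonnegative, as one sees by letting one variable tend to zero. It then extends continuously to the closed orthant.

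**Lemma 13.**

1. *If $Q$ is a Puiseux form of degree two with $0\le Q\le H$, then there is a constant $c$ such that $Q=cH$ on every $\Gamma_j$.*
2. *If $g$ is a Puiseux form of degree one with $g^2\le H$, then $g(e_j)=0$ for all $j$.*

*Proof.* Substitute $w_i=u_i^N$ to clear denominators. On $\Gamma_j$, the function $Q$ becomes a ternary form of degree $2N$ with $0\le Q\le R^2$ on the orthant, where
$$R=u_{j-1}^N-u_j^N+u_{j+1}^N.$$
The projective curve $R=0$ is smooth, hence irreducible, and has infinitely many positive real points. So $R$ divides $Q$. Since $|Q/R|\le|R|$ on the orthant, $R$ also divides $Q/R$. Thus $Q=c_jR^2$ on $\Gamma_j$. Neighbouring faces share a vector $e_i$, at which $H=1$, so all $c_j$ agree.

For part 2, apply part 1 to $g^2$. This gives $g=\pm\sqrt c\,(w_{j-1}-w_j+w_{j+1})$ on $\Gamma_j$, as polynomials in $u$. Hence $g(e_{j+1})=-g(e_j)$ for every $j$. The cycle has odd length, so all these values vanish. ∎

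*Proof of Theorem 1(c).* Let $n\ge5$. Both $\mathrm{COP}_n$ and its dual are pointed, so it suffices to show that $\mathrm{COP}_n$ is not factorizable. Suppose it is. For $x\in\mathbb R^4$, define $a(x),b(x)\in\mathbb R^5$ by
$$a_j(x)=x_1\cdots x_j,\qquad b_j(x)=x_{j+1}\cdots x_4\qquad(0\le j\le4).$$
Thus $a(0)=e_0$ and $b(0)=e_4$. For $x\in(0,1)^4$, let $v(x)$ be the copositive form $w\mapsto H(a(x)w)$ in the first five variables. Let $\ell(x)$ be evaluation at $b(x)$, padded with zeros.

Apply Lemma 10 to $x\mapsto(A(v(x)),B(\ell(x)))$. We obtain a monomial map $m$ for which
$$\phi_i(t)=A_i(v(m(t))),\qquad\chi_i(s)=B_i(\ell(m(s)))$$
extend analytically near $0$. Write $\hat a=a\circ m$ and $\hat b=b\circ m$, and define $\gamma$ by $s^\gamma=\hat a_4(s)^2$. Since $\hat a(t)\hat b(s)=\hat a_4(s)\,\hat a(t/s)$,
$$\sum_{i=1}^2\langle\chi_i(s),\phi_i(t)\rangle=H\bigl(\hat a(t)\hat b(s)\bigr)=s^\gamma H\bigl(\hat a(t/s)\bigr).$$
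This is a homogeneous polynomial in $(t,s)$ of degree $M=\sum_j\gamma_j$. Lemma 8, with all weights one, gives limit polynomials $F_i(t,s)$ for the two summands.

For fixed $z>0$, the Laurent polynomial $s\mapsto s^{-\gamma}F_i(sz,s)$ is bounded on $\mathbb R^4_{>0}$, and hence constant. So
$$F_i(t,s)=s^\gamma F_i(t/s,\mathbf 1).$$

The maps $\hat a$ and $\hat b$ are bijections from $\mathbb R^4_{>0}$ onto the slices $w_0=1$ and $w_4=1$ of $\mathbb R^5_{>0}$. Their inverses are given by monomials with rational exponents. Any polynomial in four variables is therefore the pullback, under either map, of a Puiseux form of any prescribed integer degree.

Write $F_i(t,\mathbf 1)=H_i(\hat a(t))$ with $H_i$ a Puiseux form of degree two. Then
$$F_i(t,s)=H_i\bigl(\hat a(t)\hat b(s)\bigr),\qquad H_i\ge0,\qquad H_1+H_2=H.$$
By Lemma 13(1), the value $c_i=H_i(e_j)$ is independent of $j$, and $c_1+c_2=1$.

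Apply Proposition 7 to the map $\phi_1$ and the functionals $\chi_1(\tau\mathbf 1)$. The limit is $H_1(\hat a(t))$. We obtain a Puiseux form $g$ of degree one with $g^2\le H_1\le H$ and $g(e_0)^2=c_1$. Lemma 13(2) gives $c_1=0$.

Now apply Proposition 7 to the map $\chi_2$ and the functionals $\phi_2(\tau\mathbf 1)$. The limit is $H_2(\hat b(s))$. The same argument at $e_4$ gives $c_2=0$. This contradicts $c_1+c_2=1$, and completes the proof of Theorem 1. ∎
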